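\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\ep}{\epsilon}
\newcommand{\st}{\chi_{\rm st}}
\newcommand{\tsp}{\tau_{\rm spec}}
\newcommand{\tfz}{\tau_{\rm FZ}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Analytic torsion for singular Calabi-Yau varieties]{Analytic torsion for Calabi-Yau varieties with conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

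\begin{abstract}
Let $X$ be a Calabi-Yau variety with isolated log terminal singularities, whose Ricci-flat metric is asymptotic at each of them to a cone with smooth link. No rate of convergence is assumed. We prove that the BCOV torsion of this singular metric exists. Up to one constant for each tangent cone, it gives the invariant that Fu and Zhang defined by resolution of singularities. We also prove that the stringy Euler number of $X$ is read off from the constant term of a heat trace on its regular locus. The results apply to all nodal Calabi-Yau varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ray and Singer \cite{RS} built the holomorphic analytic torsion of a compact K\"ahler manifold from the spectra of its Laplacians, and evaluated it for elliptic curves by Kronecker's limit formula. For Calabi-Yau manifolds, Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} singled out one combination of torsions as the genus one amplitude of mirror symmetry. After a normalization due to Fang-Lu-Yoshikawa \cite{FLY} and Eriksson-Freixas i Montplet-Mourougane \cite{EFM}, it depends only on the complex structure. It is then called the BCOV invariant.

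For a singular Calabi-Yau variety $X$ there are two candidates for this invariant. The first is spectral. The variety carries a singular Ricci-flat metric \cite{EGZ}, and one can try to form the torsion of its $L^{2}$ Laplacians. The second is the invariant $\tfz(X)$ of Fu and Zhang \cite{FZ}, based on Y.~Zhang's invariant of pairs \cite{YZ}. It is a weighted sum over the strata of a log resolution, with weights coming from motivic integration, and it makes no use of the Ricci-flat metric.

Dai and Yoshikawa \cite{DY} computed the first candidate for log-Enriques surfaces with singularities of type $\frac14(1,1)$ and found a Borcherds product. They asked how it is related to the second \cite[Problem 9.4]{DY}, and the introduction of \cite{FZ} raises this question for orbifolds. Earlier, Yoshikawa \cite{Y} had compared Borcea-Voisin orbifolds with their crepant resolutions by computing both sides. We know of no comparison in the literature beyond quotient singularities, even for a threefold with one node.

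In this paper we compare the two candidates in every dimension $n\geq2$, for all singularities that are {\em conical} in the sense of Definition~\ref{def:conical}. This only means that the rescaled metrics converge to a cone with smooth link. The germ need not be biholomorphic to the cone, and the convergence may be arbitrarily slow. Let $\Delta_{k}$ be the $L^{2}$ Hodge Laplacian on the $k$-forms of $X^{\circ}=X\setminus\Sing X$, and set
\begin{equation}\label{eq:Theta}
\Theta_{X}(t)=\frac12\sum_{k=0}^{2n}(-1)^{k}(k-n)^{2}\Tr e^{-t\Delta_{k}},
\quad
a(X)=\frac1{4\pi}\int_{X^{\circ}}\omega\wedge c_{n-1}(X^{\circ},\omega).
\end{equation}
Let $\st(X)\in{\bf Q}$ be Batyrev's stringy Euler number \cite{Ba}.

\begin{theorem}\label{thm:A}
Let $(X,\omega)$ be a Ricci-flat Calabi-Yau variety with conical singularities. Then
$$
\Theta_{X}(t)=\frac{a(X)}{t}+\frac{n}{12}\,\st(X)+\varrho(t),
$$
where $\varrho(t)\to0$ as $t\to0$ and the improper integral $\int_{0}^{1}\varrho(t)\,dt/t$ converges.
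\end{theorem}

Thus the stringy Euler number is determined by the spectrum of the regular locus, with no twisted sectors. The convergence of the integral is exactly what is needed to define the BCOV torsion of $(X,\omega)$. Normalizing its logarithm as in the smooth case, we obtain a real number $\tsp(X,\omega)$; see Definition~\ref{def:spec}. Our main result identifies it.

\begin{theorem}\label{thm:B}
There are constants $c(\cC)$, each depending only on the K\"ahler cone $\cC$, such that for every Ricci-flat Calabi-Yau variety $(X,\omega)$ with conical singularities,
$$
\tsp(X,\omega)=\tfz(X)+\sum_{x\in\Sing X}c(\cC_{x}),
$$
where $\cC_{x}$ is the tangent cone at $x$.
\end{theorem}

For instance, the torsion of a nodal Calabi-Yau threefold gives the BCOV invariant of any projective small resolution, up to a universal constant for each node. The spectral invariant also satisfies the holomorphic anomaly equation on equisingular nodal families. The constant $c(\cC)$ is obtained as a renormalized torsion of a resolution of $\cC$. We do not evaluate it, and we do not treat tangent cones with singular links.

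Spectral geometry on conical spaces goes back to Cheeger \cite{C1}, \cite{C2}. For the real analytic torsion of cones, see \cite{MV}. The behavior of eigenvalues, determinants and real torsion when a smooth metric degenerates to an exact cone was studied by Ann\'e-Takahashi \cite{AT}, Sher \cite{Sh}, Guillarmou-Sher \cite{GS} and Lye-Vertman \cite{LV}. These works need precise asymptotics of the metric. A singular Ricci-flat metric, however, can approach its tangent cone more slowly than any power of the distance, as J.~Zhang showed \cite{JZ}. The usual theory of heat expansions does not cover that case.

Two ideas of the proof come from \cite{DY}. One is to glue in a small resolved cone. The other is to deduce the existence of a limit afterwards from the anomaly formula. We use them in the opposite direction. We do not start from a torsion of $X$; we study its heat trace at time $t$ by resolving $X$ at a scale $\ep$ comparable to $\sqrt t$. This requires two further ingredients. The first is a simultaneous resolution of the singularity and its tangent cone, built with the function theory of Donaldson and Sun \cite{DS}. The second is a scale invariant comparison of heat traces, which is uniform over a quasi-isometry class of metrics. This uniformity is the reason no rate is needed.

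This paper is organized as follows. Sections~2 and 3 recall conical singularities and BCOV invariants. In Section~4 we construct the resolutions and their metrics. In Section~5 we compare spectra, heat traces and covolumes. In Section~6 we prove the two theorems, and in Section~7 we give applications.

\section{Calabi-Yau varieties with conical singularities}

\subsection{Conical Ricci-flat metrics}
A {\em Calabi-Yau variety} is a normal projective variety $X$ of dimension $n\geq2$ with log terminal singularities and $K_{X}\sim_{\bf Q}0$. Each K\"ahler class contains a singular Ricci-flat metric \cite{EGZ}. We write $\omega$, $g$, $J$ for its K\"ahler form, Riemannian metric and complex structure on $X^{\circ}$. Its volume form is $\mu=|\gamma|^{2/d}$, for a suitable trivialization $\gamma$ of some $K_{X^{\circ}}^{\otimes d}$.

By a {\em cone} we mean a Ricci-flat K\"ahler cone $\cC$ with metric $g_{\cC}=dr^{2}+r^{2}g_{S}$, where the link $S$ is a compact manifold. Its K\"ahler form is $\omega_{\cC}=i\partial\bar\partial r^{2}/2$. Together with its vertex, $\cC$ is a normal affine variety. It is embedded in ${\bf C}^{N}$ by holomorphic functions $z_{1},\dots,z_{N}$ that are homogeneous under dilations, of real weights $w_{j}>0$; see \cite[\S2.3]{JZ}.

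\begin{definition}\label{def:conical}
An isolated singular point $x$ of $(X,\omega)$ is {\em conical} with tangent cone $\cC$ if there is a diffeomorphism $P$ from $\{0<r<r_{0}\}\subset\cC$ onto a punctured neighborhood of $x$ such that, as $r\to0$, we have $P\to x$ and
$$
r^{j}\left(|\nabla^{j}(P^{*}g-g_{\cC})|+|\nabla^{j}(P^{*}J-J_{\cC})|\right)\to0\qquad(j\geq0).
$$
\end{definition}

We regard $r$ as a function near $x$. After reparametrizing $P$ away from the vertex, we may take $r_{0}=4$. The definition is weaker than those of \cite{HS}, \cite{JZ}, which ask for a rate $O(r^{\delta})$. It holds in the following cases.
\begin{itemize}
\item[(i)] The germ $(X,x)$ is biholomorphic to the germ of a cone. This covers nodes and isolated quotient singularities. The result is due to Hein-Sun \cite{HS} under additional hypotheses, and to J.~Zhang \cite[Th.\,1.4]{JZ} in general.
\item[(ii)] More generally, the two cones in the Donaldson-Sun degeneration of $(X,x)$ agree and have smooth link \cite[Th.\,1.4]{JZ}.
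\item[(iii)] $X$ is a non-collapsed limit of polarized Ricci-flat manifolds, and the curvature blows up at most quadratically at $x$. The tangent cone is then unique with smooth link \cite{DS}, \cite[\S3]{JZ}, and $P$ is obtained by patching over dyadic annuli. The rate is polynomial only in case (ii) \cite[Th.\,1.1]{JZ}.
\end{itemize}
From now on, all singular points of $X$ are conical.

\subsection{$L^{2}$ cohomology and resolutions}\label{sec:top}
The following facts are due to Cheeger \cite{C1}, \cite{C2}. They are invariant under quasi-isometry; for the eigenvalues, this follows from the min-max principle \cite{Do}. Since the links have odd dimension, $d$ has a unique closed extension in $L^{2}(X^{\circ})$. The Laplacian $\Delta=dd^{*}+d^{*}d$ has discrete spectrum, and its $j$-th non-zero eigenvalue is at least $cj^{1/n}$. Its kernel is the intersection cohomology, whose Betti numbers we denote by $b_{k}(X)$. In degree $k<n$ this kernel is $H^{k}(X^{\circ},{\bf R})$. The $L^{2}$ cohomology of a bounded cone is $H^{k}(S)$ for $k<n$ and zero for $k\geq n$.

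Let $\widetilde X\to X$ be a projective log resolution that is an isomorphism over $X^{\circ}$. Let $U$ be the preimage of a union of small conical neighborhoods of the singular points. By the decomposition theorem \cite{GM},
\begin{equation}\label{eq:purity}
H^{k}(U,{\bf R})\to H^{k}(\partial U,{\bf R})\ \text{ is surjective for }k<n\text{ and zero for }k\geq n.
\end{equation}
So the resolution and the $L^{2}$ theory of the cone give the same subspace of the cohomology of the link. Moreover, $H^{k}_{c}(U,{\bf R})\to H^{k}(U,{\bf R})$ is injective for $k\leq n$, and for $k<n$ we have the exact sequence
\begin{equation}\label{eq:ses}
0\to H^{k}_{c}(U,{\bf R})\to H^{k}(\widetilde X,{\bf R})\to H^{k}(X^{\circ},{\bf R})\to0.
\end{equation}
For every $k$, the difference $b_{k}(\widetilde X)-b_{k}(X)$ is a sum of topological invariants of the components of $U$.

The integral lattices in the first two terms of \eqref{eq:ses} determine, up to sign, a generator of $\det H^{k}(X^{\circ},{\bf R})$. Let $G_{k}(X)$ be the square of its $L^{2}$ norm. Up to a rational factor of topological nature, this is the Gram determinant of $H^{k}(X^{\circ},{\bf Z})/{\rm torsion}$. A blow-up with smooth center over $\Sing X$ adds the same summand to both lattices. Hence $G_{k}(X)$ is independent of the resolution, by weak factorization \cite{AKMW}. For a compact manifold, $G_{k}$ is the usual Gram determinant.

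\section{BCOV invariants}

\subsection{The BCOV torsion}
Let $(Y,\omega)$ be a compact K\"ahler manifold of dimension $n$, and define $\Theta_{Y}$ and $a(Y)$ by \eqref{eq:Theta}. By \cite[II, Th.\,2.16]{BGS} and the Riemann-Roch theorem,
\begin{equation}\label{eq:smooth}
\Theta_{Y}(t)=\frac{a(Y)}{t}+b(Y)+O(t),\qquad b(Y)=\frac1{12}\int_{Y}(nc_{n}+c_{1}c_{n-1}).
\end{equation}
Poincar\'e duality gives $\Theta_{Y}(\infty)=\sum_{k<n}(-1)^{k}(k-n)^{2}b_{k}(Y)$. We put
$$
\overline\Theta_{Y}=\Theta_{Y}-\Theta_{Y}(\infty),\qquad
I_{Y}(u)=\int_{u}^{\infty}\overline\Theta_{Y}(t)\frac{dt}{t}-\frac{a(Y)}{u}.
$$
The function $\zeta_{Y}(s)=\Gamma(s)^{-1}\int_{0}^{\infty}t^{s-1}\overline\Theta_{Y}(t)\,dt$ satisfies
\begin{equation}\label{eq:zeta}
\zeta_{Y}(0)=b(Y)-\Theta_{Y}(\infty),\qquad
\zeta_{Y}'(0)=\lim_{u\to0}\left\{I_{Y}(u)+\zeta_{Y}(0)\left(\log u-\Gamma'(1)\right)\right\}.
\end{equation}
Now $\frac12(p+q-n)^{2}-pq$ is a function of $p$ plus a function of $q$, and both $\partial$ and $\bar\partial$ are exact on the non-zero eigenspaces. Hence $\zeta_{Y}=\sum(-1)^{p+q}pq\,\zeta_{p,q}$, where $\zeta_{p,q}$ is the zeta function of $\Delta$ on $(p,q)$-forms. So $-\zeta'_{Y}(0)$ is the logarithm of the BCOV torsion. The covolume term that accompanies it is
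$$
G(Y)=\sum_{k<n}(-1)^{k}(k-n)\log G_{k}(Y).
$$
We define $\overline\Theta_{X}$, $I_{X}$ and $G(X)$ by the same formulas.

\subsection{The invariant of Fu and Zhang}\label{sec:FZ}
Let $\widetilde X\to X$ be as in \S\ref{sec:top}, with exceptional components $D_{i}$ of discrepancies $a_{i}>-1$. Put $D_{J}=\bigcap_{i\in J}D_{i}$, with $D_{\emptyset}=\widetilde X$. Then
$$
\st(X)=\sum_{J}\chi(D_{J})\prod_{i\in J}\frac{-a_{i}}{1+a_{i}}.
$$
The invariant $\tfz(X)$, denoted by $\tau(X)$ in \cite[\S6]{FZ}, is also a sum over the strata $D_{J}$; see \cite{YZ} and \cite[\S3]{FZ}. We separate the stratum $J=\emptyset$ from the others. For any K\"ahler form $\widetilde\omega$ on $\widetilde X$, the definition then reads
\begin{equation}\label{eq:FZ}
\begin{aligned}
\tfz(X)={}&-\zeta'_{\widetilde X}(0)+G(\widetilde X)+\sum_{k}\nu_{k}b_{k}(\widetilde X)+\frac{\st(X)}{12}\log\int_{X^{\circ}}\mu\\
&-\frac1{12}\int_{\widetilde X}\log\Big(\frac{\mu}{\widetilde\omega^{n}/n!}\Big)c_{n}(\widetilde X,\widetilde\omega)+\sum_{x\in\Sing X}L_{x}(\widetilde\omega,\mu).
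\end{aligned}
\end{equation}
The constants $\nu_{k}$ depend only on $n$ and $k$. They record the normalizations of \cite{YZ}, \cite{FZ}, such as powers of $2$ and $2\pi$.

The term $L_{x}$ collects the strata over $x$. It is a linear combination of the following quantities, with coefficients depending only on $n$ and the $a_{i}$:
\begin{itemize}
\item the logarithmic BCOV torsions of the $D_{J}$, with their covolume terms;
\item the integrals over $D_{J}$ of the top Chern form against the logarithm of the norm of the residue of $\gamma^{1/d}$;
\item the integrals over $D_{J}$ of Bott-Chern forms of the normal sequences;
\item Betti numbers of $D_{J}$, and Chern numbers of $D_{J}$ and its normal bundles.
\end{itemize}
We use three facts about \eqref{eq:FZ}.
\begin{itemize}
\item[(F1)] The right hand side is independent of $\widetilde\omega$, of the resolution, and of the scaling of $\mu$. This is proved in \cite{YZ}, \cite{FZ}.
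\item[(F2)] $L_{x}$ depends only on the data near the exceptional set over $x$, and is continuous under smooth convergence of these data.
\item[(F3)] $L_{x}(\lambda\widetilde\omega,\lambda^{n}\mu)=L_{x}(\widetilde\omega,\mu)+\ell_{x}\log\lambda$, where $\ell_{x}$ depends only on the $a_{i}$ and on Chern numbers of the strata over $x$.
\end{itemize}
Facts (F2) and (F3) hold for each item in the list separately.

\subsection{The spectral invariant}
Theorem~\ref{thm:A} justifies the following definition.

\begin{definition}\label{def:spec}
Put $b(X)=n\st(X)/12$, and define $\zeta_{X}(0)$ and $\zeta'_{X}(0)$ by \eqref{eq:zeta}. The {\em spectral BCOV invariant} of $(X,\omega)$ is
$$
\tsp(X,\omega)=-\zeta'_{X}(0)+G(X)+\sum_{k}\nu_{k}b_{k}(X)+\frac{\st(X)}{12}\log\Vol(X,\omega).
$$
\end{definition}

By Abel's theorem, $\zeta'_{X}(0)$ is the derivative from the right at $s=0$ of the spectral zeta function $\zeta_{X}(s)$. For smooth $X$, \eqref{eq:FZ} shows that $\tsp=\tfz$, the logarithm of the usual BCOV invariant.

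\section{A degenerating family of K\"ahler metrics}

Fix a conical point $x$ with tangent cone $\cC$. Let $P_{\ep}$ be the dilation of $\cC$ by $\ep$ followed by $P$.

Let $M\to\cC$ be a log resolution with exceptional divisor $D$. We say that log resolutions $X_{\ep}$ of $x$ {\em converge to} $M$ if $\{r\leq2\}\subset M$ is covered by finitely many open sets with holomorphic embeddings into $X_{\ep}$, called charts, such that:
\begin{itemize}
\item the charts cover the exceptional divisor of $X_{\ep}$ and pull it back to $D$;
\item their transition maps converge to the identity;
\item away from $D$, their compositions with $P_{\ep}^{-1}$ converge smoothly to the identity.
\end{itemize}
Patching the charts by a partition of unity gives an embedding of $\{r\leq2\}\subset M$ into $X_{\ep}$ that equals $P_{\ep}$ on $\{r\geq1\}$.

\begin{proposition}\label{prop:glue}
There are a log resolution $M\to\cC$ and a K\"ahler form $\omega_{M}$, equal to $\omega_{\cC}$ on $\{r\geq1\}$ and depending only on $\cC$, with the following property. For all small $\ep$ there is a projective log resolution $X_{\ep}\to X$ of $x$, with a K\"ahler form $\omega_{\ep}$, such that:
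\begin{itemize}
\item[(1)] $\omega_{\ep}=\omega$ outside $\{r<\ep\}$.
\item[(2)] $X_{\ep}$ converges to $M$, and $\ep^{-2}\omega_{\ep}\to\omega_{M}$ smoothly in the charts.
\item[(3)] The discrepancies $a_{i}$ depend only on $\cC$. If the $s_{i}$ are local equations of the $D_{i}$ in a chart, then $\log(n!\,\mu/\omega_{\ep}^{n})-\sum a_{i}\log|s_{i}|^{2}$ converges smoothly to a function depending only on $\cC$.
\end{itemize}
\end{proposition}

In the rest of this section we pull everything back by $P_{\ep}$. This gives a complex structure $J_{\ep}$ and a K\"ahler form $\ep^{-2}\omega$ on $\{0<r<8\}\subset\cC$. They converge to $J_{\cC}$ and $\omega_{\cC}$ in all scale invariant $C^{j}$ norms, uniformly up to the vertex. Since $X$ is normal, $J_{\ep}$-holomorphic functions extend over $x$ and obey the maximum principle.

\subsection{Holomorphic functions}
The two lemmas of this subsection follow the method of \cite[\S3]{DS}.

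\begin{lemma}\label{lem:horm}
Every polynomial on $\cC$ is a uniform limit on $\{r\leq4\}$ of $J_{\ep}$-holomorphic functions. Moreover, $\ep^{-2}\omega=i\partial\bar\partial\varphi_{\ep}$, where $\varphi_{\ep}\to r^{2}/2$ smoothly on compact subsets of $\{0<r<8\}$.
\end{lemma}

\begin{proof}
The closed $(1,1)$-form $\alpha=\ep^{-2}\omega-i\partial\bar\partial r^{2}/2$, computed with $J_{\ep}$, tends uniformly to zero. So $r^{2}$ is uniformly strictly plurisubharmonic. Hence $\{r<8\}$ is Stein, and the complement of $x$ in it has a complete K\"ahler metric. Since $\omega$ is Ricci-flat, H\"ormander's theorem \cite[Ch.\,VIII]{De} solves $\bar\partial$ there with a uniform $L^{2}$ bound.

For a polynomial $f$, the form $\bar\partial f$ tends to zero in $L^{2}$ and smoothly on annuli. Correcting $f$ gives convergence on annuli. The maximum principle, applied after subtracting $f(0)$, makes the convergence uniform.

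Radial integration from the vertex gives $\alpha=d\theta$, with $\theta$ real and $|\theta|=o(1)r$. Solve $\bar\partial v=\theta^{0,1}$ and put $\varphi_{\ep}=r^{2}/2+2\,{\rm Im}\,v$.
\end{proof}

Let ${\mathcal S}$ be the discrete set of weights of homogeneous polynomials on $\cC$. Put $\|f\|_{\rho}^{2}=\rho^{-2n}\int_{r<\rho}|f|^{2}dv_{\cC}$. For $\beta\notin{\mathcal S}$, let $V$ be the span of the homogeneous polynomials of weight $<\beta$. Let $V_{\ep}$ be the span of any $J_{\ep}$-holomorphic functions converging uniformly on $\{r\leq4\}$ to a basis of $V$.

\begin{lemma}\label{lem:order}
For every holomorphic germ $f$ at $x$, the order
$\ord f=\lim_{\rho\to0}\log\|f\|_{\rho}/\log\rho$ exists in ${\mathcal S}\cup\{\infty\}$. For $\beta\notin{\mathcal S}$ and small $\ep$, the following hold.
\begin{itemize}
\item[(1)] Every non-zero element of $V_{\ep}$ has order $<\beta$.
\item[(2)] Every bounded $J_{\ep}$-holomorphic function on $\{r<4\}$ is uniquely a sum $v+h$ with $v\in V_{\ep}$ and $\ord h>\beta$. Here $|h|\leq C\|h\|_{4}\,r^{\beta}$ on $\{r\leq3\}$.
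\item[(3)] If $f_{\ep}=v_{\ep}+h_{\ep}$ converges uniformly to $f$, then $v_{\ep}$ converges to the $V$-component of $f$.
\end{itemize}
\end{lemma}

\begin{proof}
{\em (Step 1)} By interior estimates and the maximum principle, a bound on $\|f\|_{\rho}$ bounds $f$ uniformly on smaller balls. We claim that for small $\ep$ and all $\rho\leq4$,
\begin{equation}\label{eq:three}
\|f\|_{\rho/2}\geq2^{-\beta}\|f\|_{\rho}\quad\Longrightarrow\quad\|f\|_{\rho/4}\geq2^{-\beta}\|f\|_{\rho/2}.
\end{equation}
Otherwise, rescaled counterexamples converge to a holomorphic function $f$ on the unit ball of $\cC$ with $\|f\|_{1}\leq2^{\beta}$, $\|f\|_{1/2}=1$ and $\|f\|_{1/4}\leq2^{-\beta}$. On $\cC$ we have $\|f\|_{\rho}^{2}=\sum_{w\in{\mathcal S}}c_{w}\rho^{2w}$ with $c_{w}\geq0$. Equality in the Cauchy-Schwarz inequality then makes $f$ homogeneous of weight $\beta$, which is impossible.

Since \eqref{eq:three} holds at small scales for every $\beta\notin{\mathcal S}$, the ratios $\|f\|_{\rho/2}/\|f\|_{\rho}$ of a germ converge along dyadic $\rho$. If the limit is positive, a limit of rescalings of $f$ is homogeneous. This proves the first assertion. If $\ord h>\beta$, then \eqref{eq:three} shows that no ratio of $h$ is $\geq2^{-\beta}$. This gives the bound in (2). On $V_{\ep}$ the ratio at $\rho=4$ exceeds $2^{-\beta}$, which gives (1).

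{\em (Step 2)} Let $W$ be a finite dimensional space of germs whose non-zero elements have order $<\beta$. By \eqref{eq:three} and compactness of its unit sphere, $\|f\|_{\rho/2}\geq2^{-\beta}\|f\|_{\rho}$ on $W$ for all small dyadic $\rho$. Rescale bases of $W$ that are orthonormal for $\|\cdot\|_{\rho/2}$, and pass to a limit. We get a space of the same dimension on $\cC$, on which $\|f\|_{1/2}\geq2^{-\beta}\|f\|_{1}$. It projects injectively to $V$, so $\dim W\leq\dim V$. Together with (1), this gives the decomposition in (2).

For (3), note that any limit of the $h_{\ep}$ is $O(r^{\beta})$, so it has no $V$-component. This proves (3) if $v_{\ep}$ is bounded. If $v_{\ep}$ were unbounded, division by its norm would give a non-zero element of $V$ that is $O(r^{\beta})$.
\end{proof}

\subsection{Equations of the singularity}
By Lemma~\ref{lem:order}, with $\beta$ just below $w_{j}$, we can choose $J_{\ep}$-holomorphic functions $z_{j}^{\ep}\to z_{j}$ with $\ord z_{j}^{\ep}\geq w_{j}$. Put $\Phi_{\ep}=(z_{1}^{\ep},\dots,z_{N}^{\ep})$, and for $y\in{\bf C}^{N}$ put $|y|=\max_{j}|y_{j}|^{1/w_{j}}$.

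Fix homogeneous generators $F$ of the ideal of $\cC$. Let $m$ run over their weights and the $w_{j}$. Choose $\sigma>0$ such that no interval $(m,m+\sigma]$ meets ${\mathcal S}$. Then choose $\kappa>0$ with $(1+\kappa)m<m+\sigma$ for all these $m$.

\begin{lemma}\label{lem:expand}
{\rm(1)} Let $Q$ be a homogeneous polynomial on ${\bf C}^{N}$ of weight $m$. Let $f_{\ep}\to Q|_{\cC}$ uniformly on $\{r\leq4\}$, with $f_{\ep}$ $J_{\ep}$-holomorphic of order $\geq m$. Then there are homogeneous polynomials $Q_{\ep}\to Q$ of weight $m$ such that
$$
|f_{\ep}-Q_{\ep}(\Phi_{\ep})|\leq o(1)\,r^{m+\sigma}\quad\text{on }\{r\leq3\}.
$$
{\rm(2)} There is $c>0$ such that $|\Phi_{\ep}|\geq c\,r^{1+\kappa}$ on $\{r\leq1\}$ for all small $\ep$.
\end{lemma}

\begin{proof}
(1) Apply Lemma~\ref{lem:order} to $f_{\ep}-Q(\Phi_{\ep})\to0$, with $\beta=m+\sigma$. Use monomials in $\Phi_{\ep}$ for the basis elements of $V_{\ep}$ of weight $m$. The components of lower weight vanish by Lemma~\ref{lem:order}(1), since all the other terms have order $\geq m$.

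(2) Choose $c$ with $|z|\geq2cr$ on $\cC$. The claim holds on $\{\frac12\leq r\leq1\}$. We use induction on the dyadic size of $r$, for all small $\ep$ at once. A point with coordinate $r\leq\frac12$ at scale $\ep$ has coordinate $2r$ at scale $\ep/2$. Applying (1) at scale $\ep/2$ to $2^{w_{j}}z_{j}^{\ep}$, we get at this point
$$
|2^{w_{j}}z_{j}^{\ep}-z_{j}^{\ep/2}|\leq o(1)\left(|\Phi_{\ep/2}|^{w_{j}}+(2r)^{w_{j}+\sigma}\right)\leq o(1)\,|\Phi_{\ep/2}|^{w_{j}}.
$$
The second inequality is the induction hypothesis, and $o(1)$ is independent of the step. Hence $|\Phi_{\ep}|\geq\frac12(1-o(1))\,c\,(2r)^{1+\kappa}\geq c\,r^{1+\kappa}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:glue}}
{\em (Step 1)} Over a fixed neighborhood of $\{r\leq2\}$ in ${\bf C}^{N}$, the map $\Phi_{\ep}|_{\{r<3\}}$ is proper, hence finite. Let $Z_{\ep}$ be its image there. Apply Lemma~\ref{lem:expand} to $f_{\ep}=F(\Phi_{\ep})$ and $Q=0$, where the generator $F$ has weight $m$. On $Z_{\ep}$ we get
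$$
|F(y)|\leq|Q_{\ep}(y)|+o(1)\,|y|^{(m+\sigma)/(1+\kappa)},\qquad Q_{\ep}\to0.
$$
Choose a rational vector $w'$ near $w$ in the smallest rational subspace containing $w$. All monomials of $w$-weight $m$ then have a common $w'$-weight $m'$. Define $|y|'$ by means of $w'$. Since $(m+\sigma)/(1+\kappa)>m$, we can take $w'$ so close to $w$ that
\begin{equation}\label{eq:tube}
|F(y)|\leq o(1)\,(|y|')^{m'}\qquad(y\in Z_{\ep})
\end{equation}
for all generators $F$. The choice of $w'$ depends only on $\cC$. An integral multiple of $w'$ defines an action $y\mapsto s\cdot y$ of ${\bf C}^{*}$ that preserves $\cC$. Let $\widehat\cC$ and $\widehat Z_{\ep}$ be the weighted blow-ups of $\cC$ and $Z_{\ep}$ at $0$ for this action.

{\em (Step 2)} Let $y_{0}$ be a point of $\cC$ in a slice $\{y_{j}=1\}$. Choose a neighborhood $W\times W'$ of $y_{0}$ in the slice in which $\cC$ is $W\times\{0\}$. We take this product equivariant under the finite stabilizer of $y_{0}$. For a small fixed $s_{0}$, consider the analytic set
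$$
\{(y,s)\in W\times W'\times\{0<|s|<s_{0}\}\ ;\ s\cdot y\in Z_{\ep}\}.
$$
By \eqref{eq:tube}, its $W'$-coordinate is $o(1)$, uniformly in $s$. So it is a branched cover of $W\times\{0<|s|<s_{0}\}$. The degree is one, because for $|s|>s_{0}/2$ the map $\Phi_{\ep}$ is $C^{1}$-close to the embedding of $\cC$. The set is therefore the graph of a bounded holomorphic map. This map extends over $s=0$ and tends to zero with $\ep$.

Finitely many such graphs, divided by the stabilizers, cover $\widehat Z_{\ep}$ near its exceptional divisor. They give local isomorphisms $\widehat\cC\to\widehat Z_{\ep}$ that preserve the divisor $\{s=0\}$ and whose transition maps tend to the identity. Away from this divisor, $Z_{\ep}$ is locally a small graph over $\cC$. In particular $Z_{\ep}\setminus0$ is smooth. As $\Phi_{\ep}$ is finite of degree one and $\Phi_{\ep}^{-1}(0)=\{x\}$, it is biholomorphic off $x$. Its inverse extends to the normal space $\widehat Z_{\ep}$, which is thus a modification of $(X,x)$.

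{\em (Step 3)} Apply the functorial log resolution \cite{W} to $\widehat\cC$ and $\widehat Z_{\ep}$ with their exceptional divisors. This defines $M$ and $X_{\ep}$, and the local isomorphisms lift to charts.

We check that the lifted transition maps converge. The centers of the resolution are preserved by local automorphisms of the pair. So $M$ is locally the blow-up of an ideal $(f_{1},\dots,f_{l})$ preserved by each transition map $\phi_{\ep}$. By the open mapping theorem, $f_{i}\circ\phi_{\ep}=\sum A_{ij}^{\ep}f_{j}$ with holomorphic matrices $A^{\ep}\to I$. The lift of $\phi_{\ep}$ is the restriction of $(\phi_{\ep},A^{\ep})$, acting on $\widehat\cC\times{\bf P}^{l-1}$. It tends to the identity.

{\em (Step 4)} Choose $e_{i}>0$ such that $-\sum e_{i}D_{i}$ is ample over $\cC$. A positively curved metric on it gives a function $\psi$ on $\{r\leq2\}\subset M$, locally equal to $\sum e_{i}\log|s_{i}|^{2}$ plus a smooth function, such that $i\partial\bar\partial\psi$ extends across $D$ as a K\"ahler form. For a small constant $c>0$, the function $c\psi+\frac15$ is larger than $r^{2}/2$ near $r=\frac12$ and smaller for $\frac34\leq r\leq2$. Let $\omega_{M}$ be $ic\,\partial\bar\partial\psi$ for $r\leq\frac12$. For $\frac12\leq r\leq2$, let it be $i\partial\bar\partial$ of a regularized maximum of $c\psi+\frac15$ and $r^{2}/2$.

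Transport $\psi$ to $X_{\ep}$ by the charts and a partition of unity. On overlaps, the transported functions differ by smooth functions tending to zero. Define $\ep^{-2}\omega_{\ep}$ by the same recipe, with $\varphi_{\ep}$ in place of $r^{2}/2$. This gives (1) and (2). It also shows that $-\sum e_{i}D_{i}$ is ample over $X$, so $X_{\ep}$ is projective.

{\em (Step 5)} We have $c_{1}=-\sum a_{i}[D_{i}]$ in $H^{2}(M,{\bf R})$, and the $[D_{i}]$ are linearly independent by \eqref{eq:purity}. So $M$ determines the $a_{i}$. Give the bundles ${\mathcal O}(D_{i})$ convergent Hermitian metrics, and form the function in (3) globally with the norms of their canonical sections. Its $i\partial\bar\partial$ is a combination of the Ricci form of $\omega_{\ep}$ and the curvatures of these metrics, so it converges. The function itself converges on $\{1\leq r\leq2\}$, where $n!\,\mu=\omega_{\ep}^{n}$. Elliptic estimates and uniqueness for the Dirichlet problem give (3). \qed

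\section{Spectrum and heat traces under the degeneration}

This section uses no complex geometry other than \eqref{eq:purity}. We let $S$, $\cC$, $M$ denote the disjoint unions over all singular points. As a manifold, $X_{\ep}$ is obtained from $X$ by replacing $\{r\leq\ep\}$ with $\{r\leq1\}\subset M$.

Fix a metric $g^{0}$ on $X^{\circ}$ equal to $g_{\cC}$ on $\{r<3\}$. Let $g^{0}_{\ep}$ be the metric on $X_{\ep}$ equal to $\ep^{2}g_{M}$ on the inserted piece and to $g^{0}$ elsewhere. Fix $\Lambda\geq1$. A pair of smooth metrics $(g,g_{\ep})$ on $(X^{\circ},X_{\ep})$ is {\em admissible} if
$$
\Lambda^{-1}g^{0}\leq g\leq\Lambda g^{0},\qquad
\Lambda^{-1}g^{0}_{\ep}\leq g_{\ep}\leq\Lambda g^{0}_{\ep},\qquad
g=g_{\ep}\text{ outside }\{r<\ep\}.
$$
The metrics of Proposition~\ref{prop:glue} are admissible for some $\Lambda$ independent of $\ep$. All constants below are uniform over admissible pairs.

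Let $Y,Y'$ be the spaces $X,X_{\ep}$ in either order. For $\ep\leq\rho\leq1$, let $B_{\rho}\subset Y$ be the region inside $r=2\rho$. Put $A_{\rho}=\{\rho<r<2\rho\}$ and $A'_{\rho}=\{3\rho/2<r<2\rho\}$. Norms are $L^{2}$ norms. On a subdomain, $d$ has its maximal domain.

\subsection{Local estimates}

\begin{lemma}\label{lem:transplant}
There is a linear map $E$ from the domain of $d$ on $Y$ to that on $Y'$, which changes forms only in $B_{\ep}$, such that
$$
\|Ew\|_{B_{\ep}}\leq C\left(\|w\|_{B_{\ep}}+\ep\|dw\|_{B_{\ep}}\right),\qquad\|dEw\|_{B_{\ep}}\leq C\|dw\|_{B_{\ep}}.
$$
\end{lemma}

\begin{proof}
We may use the reference metrics and scale to $\ep=1$. On $B_{1}\subset Y$, the operator $d$ has closed range and finite dimensional cohomology. So we can write $w=w_{1}+ds+h$, linearly in $w$. Here $h$ lies in a fixed finite dimensional space of closed forms, $\|w_{1}\|\leq C\|dw\|$, and $\|s\|+\|h\|\leq C\|w\|$.

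Let $\chi(r)$ vanish for $r\leq5/4$ and equal $1$ for $r\geq3/2$. By \S\ref{sec:top}, there is a closed form $h'$ on $B_{1}\subset Y'$ with $h-h'=ds'$ on $A_{1}$. Choose $h'$ and $s'$ linearly in $h$, and put $Ew=\chi w_{1}+d(\chi s+\chi s')+h'$. This equals $w$ on $A_{1}'$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $w$ be a form of degree $k<n$ in the domain of $d$ on $B_{\rho}\subset Y$. There is a form $\widetilde w$ on $B_{\rho}$ with $d\widetilde w=dw$, with $\widetilde w=w$ on $A'_{\rho}$, and with
$$
\|\widetilde w\|_{B_{\rho}}\leq C\left(\|w\|_{A_{\rho}}+\rho\|dw\|_{B_{\rho}}\right).
$$
\end{lemma}

\begin{proof}
{\em (Case 1)} Let $Y=X$ or $\rho\leq2\ep$. After scaling to $\rho=1$, the domain is uniformly quasi-isometric to a fixed one. Write $w=w_{1}+z$ with $dz=0$ and $\|w_{1}\|\leq C\|dw\|$. Since $k<n$, there is a fixed space of closed forms on $B_{1}$ that maps isomorphically onto $H^{k}(S)$. On $A_{1}$ write $z=h+ds$, with $h$ in this space and $\|h\|_{B_{1}}+\|s\|_{A_{1}}\leq C\|z\|_{A_{1}}$. Take $\widetilde w=w_{1}+h+d(\chi s)$.

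{\em (Case 2)} Let $Y=X_{\ep}$ and $\rho>2\ep$. Apply Case~1 to the form $Ew$ on $X$, and call the result $v$. Then $Ew-v$ is closed and vanishes on $A'_{\rho}$. Move it back to $X_{\ep}$ by Lemma~\ref{lem:transplant}, which keeps it closed, and subtract it from $w$. The resulting form has differential $dw$ and equals $v$ outside $B_{\ep}$. So it satisfies the required bound outside $B_{\ep}$. Finally, modify it in $B_{2\ep}$ by Case~1.
\end{proof}

\begin{lemma}\label{lem:hole}
There is $\delta\in(0,1)$ such that
$$
\|w\|^{2}_{B_{\ep}}\leq C\ep^{\delta}\left(\|w\|^{2}+\|dw\|^{2}+\|d^{*}w\|^{2}\right)
$$
for every exact or coexact form $w$ in the domain of $d+d^{*}$ on $Y$. The estimate also holds, without the last term, if $w$ has degree $<n$ and is orthogonal to all closed forms supported in $B_{1}$.
\end{lemma}

\begin{proof}
Put $\phi(\rho)=\|w\|^{2}_{B_{\rho}}$, and let $H$ be the sum in parentheses. We show that for $4\ep\leq\rho\leq1$,
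\begin{equation}\label{eq:hole}
\phi(\rho/4)\leq C\{\phi(\rho)-\phi(\rho/4)\}+C\rho H.
\end{equation}
This gives $\phi(\rho/4)\leq\frac{C}{C+1}\phi(\rho)+\rho H$, and the lemma follows by iteration. This is Widman's hole-filling argument. By the Hodge star, it suffices to treat the last assertion and exact forms of degree $\leq n$.

In the first case, $w-\widetilde w$ is closed and supported in $B_{\rho}$. Orthogonality gives $\|w\|_{B_{\rho}}\leq\|\widetilde w\|_{B_{\rho}}$, and Lemma~\ref{lem:extend} gives \eqref{eq:hole}.

In the second case, $w=dv$ with $\deg v<n$. On the annulus $A=B_{\rho}\setminus B_{\rho/4}$, the form $w$ has a primitive $v_{1}$ with $\|v_{1}\|_{A}\leq C\rho\|w\|_{A}$. The class of $v-v_{1}$ extends to $B_{\rho}$. After changing $v$ by a closed form on $B_{\rho}$, we may therefore assume $v=v_{1}$ on $A_{\rho}$. By Lemma~\ref{lem:extend} we may then arrange
$$
\|v\|_{A'_{\rho}}\leq C\rho\|w\|_{A},\qquad\|v\|_{B_{\rho}}\leq C\rho\|w\|.
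$$
Let $\chi$ be a cut-off function supported in $B_{\rho}$ and equal to $1$ on $B_{\rho}\setminus A'_{\rho}$, with $|d\chi|\leq C/\rho$. Then
$$
\phi(\rho/4)\leq\langle\chi\,dv,w\rangle=\langle\chi v,d^{*}w\rangle-\langle d\chi\wedge v,w\rangle\leq C\rho H+C\|w\|_{A}^{2}.\qedhere
$$
\end{proof}

\subsection{A comparison of eigenvalues}
Fix a degree $k$. Let $\lambda_{1}(Y)\leq\lambda_{2}(Y)\leq\cdots$ be the eigenvalues of $\Delta$ on coexact $k$-forms. As $k$ varies, these determine the non-zero spectrum in all degrees.

\begin{proposition}\label{prop:eigen}
There are $C,c,\kappa>0$ such that for all $j$,
$$
\left|\frac1{1+\lambda_{j}(X_{\ep})}-\frac1{1+\lambda_{j}(X)}\right|\leq C\ep^{\delta},\qquad\lambda_{j}(X_{\ep})\geq cj^{\kappa}.
$$
\end{proposition}

\begin{proof}
Put $\lambda=\lambda_{j}(Y)$ and $\eta=\ep^{\delta}(1+\lambda)$. Assume first that $\eta$ is smaller than a suitable constant. Let $w$ be a unit vector in the span of the first $j$ coexact eigenforms. Lemma~\ref{lem:hole} gives $\|w\|^{2}_{B_{\ep}}\leq C\eta$ and $\|dw\|^{2}_{B_{\ep}}\leq C\eta\lambda$. Write $*w=dv$, and put $w'=Ew$ and $y=dEv$. By Lemma~\ref{lem:transplant},
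$$
\|dw'\|^{2}\leq(1+C\eta)\lambda,\qquad\|y\|^{2}\leq1+C\eta,\qquad\int_{Y'}w'\wedge y\geq1-C\eta.
$$
Since $y$ is exact, the last integral involves only the coexact part of $w'$. That part therefore has norm at least $1-C\eta$. The min-max principle gives $\lambda_{j}(Y')\leq(1+C\eta)\lambda$, so
$$
(1+\lambda_{j}(Y'))^{-1}\geq(1+\lambda)^{-1}-C\ep^{\delta}.
$$
This inequality is trivial when $\eta$ is bounded below. Exchanging $Y$ and $Y'$ proves the first estimate.

Next, $X_{\ep}$ is diffeomorphic to a fixed compact manifold with distortion at most a power of $\ep^{-1}$. So $\lambda_{j}(X_{\ep})\geq c\,\ep^{p}j^{1/n}$ for some $p$. The first estimate gives a uniform positive lower bound for $\lambda_{1}(X_{\ep})$, and it also gives $(1+\lambda_{j}(X_{\ep}))^{-1}\leq C(j^{-1/n}+\ep^{\delta})$. Use the distortion bound when $\ep^{p}\geq j^{-1/2n}$, and these two bounds otherwise.
\end{proof}

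\subsection{A comparison of heat traces}
Write $\Tr'$ for the trace over the non-zero eigenvalues.

\begin{theorem}\label{thm:heat}
For all $k$ and all $t\geq\ep^{2}$,
$$
\left|\Tr'e^{-t\Delta_{k}(X_{\ep})}-\Tr'e^{-t\Delta_{k}(X)}\right|\leq C(\ep^{2}/t)^{\delta/4}.
$$
\end{theorem}

\begin{proof}
For a function $f$ on $[0,\infty)$, put $[f]=\sup(1+\lambda)^{m}(|f|+|f'|)$, with $m$ large and fixed. By Proposition~\ref{prop:eigen}, the values of $f$ at corresponding eigenvalues differ by at most $C[f]\min(\ep^{\delta},j^{-4})$. Hence
\begin{equation}\label{eq:f}
\left|\Tr'f(\Delta_{k}(X_{\ep}))-\Tr'f(\Delta_{k}(X))\right|\leq C[f]\,\ep^{\delta/2}.
\end{equation}
For $t\geq1$, take $f(\lambda)=e^{-t\lambda}$, cut off below the uniform spectral gap. Then $[f]\leq Ce^{-ct}$, which suffices.

Let $t\leq1$. Apply a partition of unity in $s$ to the formula
$$
e^{-\lambda}=(4\pi)^{-1/2}\int e^{-s^{2}/4}\cos(s\sqrt\lambda)\,ds.
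$$
We obtain $e^{-\lambda}=\sum_{l\geq1}f_{l}(\lambda)$, where $f_{l}$ involves only $|s|\leq l$ and $[f_{l}]$ decays faster than any power of $l$. By finite propagation speed \cite{CGT}, $f_{l}(t\Delta)$ moves supports by at most $l\sqrt t$. Put $\rho=C_{0}l\sqrt t$, with $C_{0}$ large depending on $\Lambda$. The difference of the full traces of $f_{l}(t\Delta_{k})$ on $X_{\ep}$ and $X$ then depends only on the two metrics inside $r=\rho$.

If $\rho\geq1$, then $[f_{l}(t\,\cdot)]\leq Cl^{2m}[f_{l}]$, and we use \eqref{eq:f} directly.

If $\rho<1$, dilate the region inside $r=2\rho$ by $\rho^{-1}$ and multiply both metrics by $\rho^{-2}$. Interpolate linearly to $g^{0}$ on $\{1\leq r\leq2\}$. The result is an admissible pair, with the same $\Lambda$ and with parameter $\ep/\rho$. Replace $t$ by $t/\rho^{2}=(C_{0}l)^{-2}$. The difference of the full traces is unchanged, and so are the dimensions of the kernels. Now apply \eqref{eq:f} to the new pair.

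In both cases the $l$-th term is at most $Cl^{2m}[f_{l}](\ep/\sqrt t)^{\delta/2}$. Summing over $l$ completes the proof.
\end{proof}

\subsection{Behavior of the covolumes}
For $k<n$ and $\xi\in H^{k}_{c}(M,{\bf R})$, let $\|\xi\|_{M}$ be the infimum of the norms of its compactly supported representatives. This is a Euclidean norm, because a non-zero class remains non-zero in the cohomology of $\{r\leq1\}$. Let $G_{k}(M)$ be the Gram determinant of the integral lattice for this norm.

\begin{proposition}\label{prop:gram}
For the metrics of Proposition~\ref{prop:glue} and for $k<n$,
$$
G_{k}(X_{\ep})=\ep^{2(n-k)\dim H^{k}_{c}(M)}\,G_{k}(M)\,G_{k}(X)\,(1+o(1)).
$$
\end{proposition}

\begin{proof}
We determine the quotient norm and the subspace norm in \eqref{eq:ses}.

Fix a class in $H^{k}(X^{\circ},{\bf R})$. Let $w$ be the closed form on $Y$ of least norm that represents it outside $B_{1}$. Then $w$ is orthogonal to the closed forms supported in $B_{1}$. By Lemmas~\ref{lem:transplant} and \ref{lem:hole}, $Ew$ is a competitor on $Y'$ with $\|Ew\|^{2}\leq(1+C\ep^{\delta})\|w\|^{2}$. So the quotient norm converges to the $L^{2}$ norm of $X$.

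Now let $\xi\in H^{k}_{c}(M,{\bf R})$. Let $w$ be its harmonic representative on $X_{\ep}$, and measure norms with $\ep^{-2}g_{\ep}$. These metrics converge to $g_{M}$ on compact sets, so $\limsup\|w\|\leq\|\xi\|_{M}$. Given $l$, one of the annuli $A_{\ep},A_{2\ep},\dots,A_{2^{l}\ep}$ contributes at most $C/l$ to $\|w\|^{2}$. The form $w$ is exact on this annulus. Cutting off its primitive of least norm, we get a closed form with compact support in $M$ and squared norm at most $\|w\|^{2}+C/l$. Its class is $\xi$, because $H^{k}_{c}(M)\to H^{k}(M)$ is injective. Letting $\ep\to0$ and then $l\to\infty$ gives $\liminf\|w\|\geq\|\xi\|_{M}$.

Finally, passing from $\ep^{-2}g_{\ep}$ to $g_{\ep}$ multiplies squared norms by $\ep^{2(n-k)}$.
\end{proof}

\section{Behavior of the BCOV torsion}

We now use the resolutions $(X_{\ep},\omega_{\ep})$ of Proposition~\ref{prop:glue} at all singular points. We call a quantity {\em local} if it is a sum over $x\in\Sing X$ of terms depending only on $\cC_{x}$, and possibly on the parameter $K$ introduced below.

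\subsection{Small time}
On a complete Riemannian manifold of dimension $2n$, the pointwise density corresponding to $\Theta(t)$ has an expansion $\sum_{j\geq-n}e_{j}(y)t^{j}$. Let $R(t,y)$ be this density minus the terms with $j\leq0$. By \eqref{eq:smooth},
\begin{equation}\label{eq:R}
R_{\ep}(s):=\int_{X_{\ep}}R(\ep^{2}s,y)\,dv=\Theta_{X_{\ep}}(\ep^{2}s)-\frac{a(X_{\ep})}{\ep^{2}s}-b(X_{\ep}).
\end{equation}

\begin{lemma}\label{lem:small}
For $0<s\leq K$ we have $|R_{\ep}(s)|\leq C_{K}s$. As $\ep\to0$, $R_{\ep}(s)$ converges to $R_{M}(s):=\int_{M}R(s,y)\,dv$. Moreover, $a(X_{\ep})=a(X)+\ep^{2}(a_{M}+o(1))$, where $a_{M}$ is local.
\end{lemma}

\begin{proof}
Extend $r$ by a constant outside the conical neighborhoods. At scale $r+\ep$, the metric $g_{\ep}$ has uniformly bounded geometry to all orders. The heat parametrix and finite propagation speed \cite{CGT} give
$$
|R(t,y)|\leq C_{K}\,t\,(r+\ep)^{-2n-2}\qquad(t\leq K\ep^{2}).
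$$
Integration gives the bound. It also shows that the region $\{r\geq l\ep\}$ contributes $O(l^{-2}+\ep^{2})$. On the remaining region, the rescaled metrics converge smoothly to $g_{M}$, and so do the heat kernels.

The integrals defining $a(X_{\ep})$ and $a(X)$ differ only inside $r=\ep$. Rescale that region. On $X_{\ep}$ use Proposition~\ref{prop:glue}(2). On $X$ use dominated convergence, with the bound $|c_{n-1}|\leq Cr^{2-2n}$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and \ref{thm:B}}
Fix $K\geq1$ and put $u=K\ep^{2}$. Below, $o(1)$ refers to $u\to0$ with $K$ fixed. The constant in $O(K^{-\delta/4})$ is independent of $u$ and $K$.

{\em (Step 1)} By \eqref{eq:zeta} and \eqref{eq:R},
$$
\zeta'_{X_{\ep}}(0)=I_{X_{\ep}}(u)+\zeta_{X_{\ep}}(0)\left(\log u-\Gamma'(1)\right)+\int_{0}^{K}R_{\ep}(s)\frac{ds}{s}.
$$
Integrate the estimate of Theorem~\ref{thm:heat} over $t\geq u$ against $dt/t$, and use Lemma~\ref{lem:small}. We get
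\begin{equation}\label{eq:one}
\begin{aligned}
\zeta'_{X_{\ep}}(0)={}&I_{X}(u)+\zeta_{X_{\ep}}(0)\left(\log u-\Gamma'(1)\right)\\
&+\int_{0}^{K}R_{M}(s)\frac{ds}{s}-\frac{a_{M}}{K}+o(1)+O(K^{-\delta/4}).
\end{aligned}
\end{equation}
Proposition~\ref{prop:gram} gives
\begin{equation}\label{eq:two}
G(X_{\ep})=G(X)-\{\Theta_{X_{\ep}}(\infty)-\Theta_{X}(\infty)\}\log\ep^{2}+\text{local}+o(1).
\end{equation}

Now take $(\widetilde X,\widetilde\omega)=(X_{\ep},\omega_{\ep})$ and $\mu=\omega^{n}/n!$ in \eqref{eq:FZ}. The integrand involving $c_{n}$ vanishes outside $\{r<\ep\}$. Its integral is invariant under $(\omega_{\ep},\mu)\mapsto(\ep^{-2}\omega_{\ep},\ep^{-2n}\mu)$. By Proposition~\ref{prop:glue}, it converges to a local quantity. By (F2) and (F3),
\begin{equation}\label{eq:L}
\sum_{x}L_{x}(\omega_{\ep},\mu)=\ell\log\ep^{2}+\text{local}+o(1),
\end{equation}
where $\ell=\sum_{x}\ell_{x}$ is local. The differences $b_{k}(X_{\ep})-b_{k}(X)$ are local as well.

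Put $\beta=b(X_{\ep})-\ell$. Since $c_{1}(X_{\ep})$ is supported on the exceptional divisor, $\beta$ is $n\chi(X^{\circ})/12$ plus a local quantity. In particular, it is independent of $\ep$. Define
$$
\begin{aligned}
T(u)={}&-I_{X}(u)-\{\beta-\Theta_{X}(\infty)\}\left(\log u-\Gamma'(1)\right)\\
&+G(X)+\sum_{k}\nu_{k}b_{k}(X)+\frac{\st(X)}{12}\log\Vol(X,\omega).
\end{aligned}
$$
Substitute \eqref{eq:one}--\eqref{eq:L} and $\log\ep^{2}=\log u-\log K$ into \eqref{eq:FZ}. The coefficient of $\log u$ is
$$
-\zeta_{X_{\ep}}(0)-\Theta_{X_{\ep}}(\infty)+\Theta_{X}(\infty)+\ell=-\{\beta-\Theta_{X}(\infty)\}.
$$
By (F1), the left hand side of \eqref{eq:FZ} does not depend on $\ep$. Collecting the local terms, we obtain
\begin{equation}\label{eq:main}
T(u)=\tfz(X)+\sum_{x}c(\cC_{x},K)+o(1)+O(K^{-\delta/4}),
\end{equation}
where $c(\cC,K)$ depends only on $\cC$ and $K$.

{\em (Step 2)} The function $T(u)$ does not involve $K$. By \eqref{eq:main}, its upper and lower limits as $u\to0$ are finite and differ by $O(K^{-\delta/4})$, for every $K$. So $T(0):=\lim_{u\to0}T(u)$ exists.

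To separate the singular points, resolve each $x$ at its own scale $(u/K_{x})^{1/2}$, with $K\leq K_{x}\leq2K$. These metrics are admissible with parameter $\ep$ and a fixed larger $\Lambda$. Step~1 applies unchanged and gives
$$
T(0)=\tfz(X)+\sum_{x}c(\cC_{x},K_{x})+O(K^{-\delta/4}).
$$
Varying one $K_{x}$ shows that $|c(\cC_{x},K')-c(\cC_{x},K)|\leq CK^{-\delta/4}$ for $K\leq K'\leq2K$. Summing over dyadic intervals, we see that $c(\cC_{x}):=\lim_{K\to\infty}c(\cC_{x},K)$ exists. It depends only on $\cC_{x}$, and
\begin{equation}\label{eq:final}
T(0)=\tfz(X)+\sum_{x}c(\cC_{x}).
\end{equation}

{\em (Step 3)} Replace $\omega$ by $\lambda\omega$, with $\lambda>0$. The tangent cones do not change. Hence neither $\beta$ nor the right hand side of \eqref{eq:final} changes. On the other hand, $I_{X}(u)$ becomes $I_{X}(u/\lambda)$, the term $G(X)$ decreases by $\Theta_{X}(\infty)\log\lambda$, and the volume is multiplied by $\lambda^{n}$. So $T(0)$ increases by $\{n\st(X)/12-\beta\}\log\lambda$. Therefore
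$$
\beta=\frac{n}{12}\,\st(X).
$$
The existence of $T(0)$ now says that $\int_{0}^{1}\varrho(t)\,dt/t$ converges. Moreover $T(0)=\tsp(X,\omega)$, so \eqref{eq:final} is Theorem~\ref{thm:B}.

{\em (Step 4)} It remains to show that $\varrho(u)\to0$. By Theorem~\ref{thm:heat}, \eqref{eq:R} and Lemma~\ref{lem:small},
$$
\overline\Theta_{X}(u)-\frac{a(X)}{u}=\zeta_{X_{\ep}}(0)+R_{M}(K)+\frac{a_{M}}{K}+o(1)+O(K^{-\delta/4}).
$$
Here $\zeta_{X_{\ep}}(0)$ is independent of $\ep$. As in Step~2, $\varrho(u)$ has a limit as $u\to0$. This limit is zero, because $\int_{0}^{1}\varrho(t)\,dt/t$ converges. This proves Theorem~\ref{thm:A}. \qed

\section{Applications}

\subsection{Nodal Calabi-Yau varieties}
By \cite{HS} and \cite[Th.\,1.4]{JZ}, a node is conical for every K\"ahler class, and its tangent cone is the Ricci-flat quadric cone. Let $c_{\rm node}(n)$ be the constant of that cone. Fu and Zhang proved that $\tfz$ is a birational invariant of Calabi-Yau varieties with canonical singularities \cite[Th.\,B]{FZ}. Theorem~\ref{thm:B} therefore gives the following.

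\begin{corollary}
Let $X$ be an $n$-dimensional Calabi-Yau variety whose singularities are $k$ nodes. Then
$$
\tsp(X,\omega)=\tfz(X)+k\,c_{\rm node}(n).
$$
In particular, $\tsp(X,\omega)$ is independent of the K\"ahler class. If $X$ is birational to a projective Calabi-Yau manifold $X'$, for example a projective small resolution of a threefold, then $\tsp(X,\omega)-k\,c_{\rm node}(n)$ is the logarithmic BCOV invariant of $X'$.
\end{corollary}

The curvature formula \cite[Th.\,C]{FZ} likewise becomes a statement about the singular metrics.

\begin{corollary}
Let $\{X_{s}\}$ be a flat, locally trivial family of Calabi-Yau varieties over a complex manifold. Let $\omega_{s}$ be Ricci-flat metrics with conical singularities whose tangent cones are independent of $s$, as is the case for nodal families. Then $s\mapsto\tsp(X_{s},\omega_{s})$ is smooth, and
$$
\frac{\bar\partial\partial}{2\pi i}\,\tsp=\omega_{\rm Hdg}-\frac{\st}{12}\,\omega_{\rm WP},
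$$
where $\omega_{\rm Hdg}$ and $\omega_{\rm WP}$ are the stringy Hodge form and the Weil-Petersson form of \cite{FZ}.
\end{corollary}

\subsection{log-Enriques surfaces}
Log terminal surface singularities are isolated quotient singularities. So both theorems apply to log-Enriques surfaces of any index.

Let $Y$ be a good log-Enriques surface in the sense of \cite{DY}, with $k\leq9$ singular points. Its minimal resolution has Euler number $12+k$ and contains $k$ exceptional curves of discrepancy $-\frac12$. Hence $\st(Y)=(12-k)+4k=12+3k$. Also $G(Y)=-2\log\Vol(Y,\omega)$. So the volume enters $e^{\tsp}$ with the exponent
$$
-2+\frac{\st(Y)}{12}=\frac{k-4}{4}.
$$
This is the exponent found in \cite[\S9.1]{DY} by a computation on the orbifold. Thus $e^{\tsp}$ is the BCOV invariant of \cite{DY}, up to a factor depending only on $k$. Combining Theorem~\ref{thm:B} with \cite[Th.\,9.2]{DY}, we get
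$$
\tfz(Y)=\tfrac12\log\|\Phi_{V}(\overline\varpi(Y))\|+{\rm const}.
$$
Here $\Phi_{V}$ is the Borcherds product attached to a Del Pezzo surface of degree $k$, $\overline\varpi(Y)$ is the period, and the constant depends only on the deformation type of $Y$. The invariant of the pair in \cite[Problem 9.4]{DY} differs from $\tfz(Y)$ by a topological term, so this is the comparison asked for there.

\begin{problem}
Evaluate $c_{\rm node}(3)$. More generally, express $c(\cC)$ in terms of the spectrum of the link.
\end{problem}

\begin{problem}
Do Theorems~\ref{thm:A} and \ref{thm:B} have analogues for isolated singularities whose tangent cone has a singular link?
\end{problem}

\end{document}
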